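\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks[1]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\title{An $h$-principle for the Ricci flow.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that on a connected non-compact manifold of dimension $n\ge3$, \emph{every} smooth path of Riemannian metrics can be approximated by smooth Ricci flows with the same initial value. The approximation is uniform over the manifold, includes the curvature and any number of its derivatives, and holds outside a set of times of arbitrarily small measure. In particular, the flow can carry any metric arbitrarily close to any other in any prescribed time. If the path consists of complete metrics, the flows are complete outside a set of times of Hausdorff dimension zero. On a closed manifold the same approximation is achieved by forcing the flow in an arbitrarily small ball. The proof rests on an oscillating boundary layer which compresses a region of the manifold and then restores it with a different metric.
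\end{abstract}
\tableofcontents

\section{Introduction}\label{intro}

A basic problem for the Ricci flow $\partial_tg=-2\Ric(g)$ is to decide what a solution should be when the initial metric is singular, incomplete or of unbounded curvature. Hamilton \cite{H}, Shi \cite{Shi} and Chen and Zhu \cite{CZ} settled existence and uniqueness for closed manifolds and for complete metrics of bounded curvature. Cabezas-Rivas and Wilking \cite{CRW} and Simon and Topping \cite{ST} constructed flows under lower curvature bounds, and Lee \cite{L} proved uniqueness among complete flows with $|\Rm|\le C/t$. Angenent, Caputo and Knopf \cite{ACK} started the flow from neck-pinch singularities. Alexakis, Chen and Fournodavlos \cite{ACF} found singular solitons whose singularity opens up under the flow, and proved that this evolution is well posed for spherically symmetric perturbations in weighted Sobolev spaces. In each uniqueness theorem the solution is selected by a side condition, such as a curvature bound, completeness, or a function space with a boundary condition.

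Completeness alone is often enough. On surfaces, Giesen and Topping \cite{GT} and Topping \cite{T2} showed that every metric has a unique instantaneously complete flow. Chen \cite{C} proved that a complete flow starting from Euclidean $\R^3$ is static, and Huang and Peng \cite{HP1,HP2} have recently extended this, together with pseudolocality, to complete flows in all dimensions. Examples of unexpected behavior of incomplete flows are given in \cite{T1} and \cite[Examples 1--3]{T3}. These live on surfaces, where even an incomplete flow preserves the conformal class and stays below the complete one. In higher dimensions the equation has been expected to impose constraints of its own. For instance, it is conjectured in \cite[Example 4]{T3} that a chain of ever thinner necks admits no smooth flow; Chen and Gu \cite{CG} constructed a metric with no complete non-collapsed flow.

We ask here which evolutions the equation allows when no side condition is imposed. In dimension $n\ge3$, the answer is that it approximately allows all of them. Let $M$ be connected and non-compact and let $\bar g(t)$, $t\in[0,T]$, be \emph{any} smooth family of metrics on $M$. Our main result is that for every $k$ and every positive continuous function $\varepsilon$ on $M$ there is a smooth Ricci flow $g(t)$ on $M\times[0,T]$ with $g(0)=\bar g(0)$ and
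\begin{align}\label{main}
|g(t)-\bar g(t)|+\sum_{i=0}^k\big|\nabla^i\Rm(g(t))-\nabla^i\Rm(\bar g(t))\big|<\varepsilon\qquad\text{on all of }M,
\end{align}
for $t=T$ and for all $t$ outside a set of arbitrarily small measure. Moreover, for all $t$ outside a set of Hausdorff dimension zero, (\ref{main}) holds off a compact subset of $M$. See Theorem \ref{thm} for the full statement.

Thus the Euclidean metric on $\R^n$ can flow, in unit time, to a complete metric whose sectional curvatures are all within $10^{-6}$ of $-1$, through metrics that are complete for almost every $t$. The uniqueness theorems of Chen and of Huang and Peng therefore fail entirely if completeness is waived on a null set of times. Every metric on $M$, including the chain of necks, has an immortal flow which is complete with bounded curvature for almost every $t$ and whose orbit is dense in the space of all metrics (Corollary \ref{cor2}). On a closed manifold we obtain global approximate controllability, in arbitrarily short time, from an arbitrarily small ball (Theorem \ref{closed}).

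The limits of the result should be made clear. At the exceptional times our flows are smooth but far from $\bar g$, and we give no curvature bounds there. These times cannot be dispensed with, and the theorem is false for surfaces (Remark \ref{sharp}). We also do not claim that $g(t)-\bar g(t)$ is small in $C^1$ in fixed coordinates.

\subsection{Outline of the ideas}

Following Nash \cite{N}, we write a change of metric as a sum of primitive changes $a\,df^2$ and realize these one at a time. Suppose that the equation is to hold on a compact set $B$, and that the level sets of $f$ are spheres which emanate from a point outside $B$. We let one of these spheres, the \emph{wall}, expand across the support of $a$, pushing the points of $B$ ahead of it. The region behind the wall then contains no point of $B$, so we may add $a\,df^2$ to the metric there at no cost. Finally the wall retreats and lays every point back almost where it found it. The whole process takes as little time as we wish.

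In Section \ref{layers} we construct the walls. Next to the wall the tangential metric oscillates with amplitude $\ell^{1/2}$ and period of order $\ell^2$, in a layer of width $\ell\ll1$. This produces a mean normal drift of order one, as in the steady streaming of a viscous fluid \cite{R}. Its normal derivative is the average of $|\mathrm{II}|^2-(\tr\mathrm{II})^2$, where $\mathrm{II}$ is the second fundamental form of the level sets. The idea comes from \cite{ACF}. For a flow $\chi^2dx^2+\psi^2g_{\mathbb S^m}$ with arc length $s$ one has
\begin{align*}
\partial_t\log\frac{\chi}{\psi^m}=m(m-1)\frac{1-\psi_s^2}{\psi^2},
\end{align*}
and $\chi/\psi^m$ is, after normalization, the unknown $\eta$ which is used there to eliminate second derivatives. The term $-m(m-1)\psi_s^2/\psi^2$ is the quadratic form above. For $m=n-1\ge2$ this form is indefinite: conformal oscillations push and trace-free oscillations pull.

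The main difficulty is to undo the compression. If the points accumulated at a non-degenerate zero of the drift relative to the wall, they would be compressed by a factor $e^{-c/\ell}$, and no asymptotic construction could be accurate enough to restore them. We therefore combine three frequencies so that the relative drift has a double zero, with a prescribed leading coefficient, to all orders in $\ell$. The compression is then only polynomial in $\ell$.

Section \ref{problem} states the results. In Section \ref{iteration} we derive them from the realization of one primitive change (Proposition \ref{step}), by a splitting argument and an exhaustion of Runge type. Section \ref{basic} proves that proposition. There we correct the formal layer to an exact solution, using a barrier of Hardy type, and follow the trajectories in a coordinate that undoes the compression.

The form of the theorem is modelled on the $h$-principles of Nash and Gromov \cite{N,G} and on convex integration in fluids \cite{DS}. Moving material by means of controls applied elsewhere is the theme of the work of Coron \cite{Co} and of Glass and Horsin \cite{GH} on the Euler equations. No results from these works are used.

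\section{Oscillating layers}\label{layers}

\subsection{The flow with a shift}

Throughout, $n=m+1\ge3$. A \emph{path} is a smooth one-parameter family of Riemannian metrics. A \emph{pair} $(g,X)$ consists of a path and a smooth time-dependent vector field, and its \emph{defect} is
\begin{align*}
E(g,X)=\partial_tg+\mathcal L_Xg+2\Ric(g),&&E(g):=E(g,0).
\end{align*}
If $\Phi_t$ is the flow of $X$, then
\begin{align}\label{pull}
E(\Phi_t^*g)=\Phi_t^*E(g,X).
\end{align}
Hence $\Phi_t^*g$ is a Ricci flow on an open set $V$ provided that the defect vanishes along the trajectories of $X$ which start in $V$. We also note that two Ricci flows on consecutive closed time intervals which agree at the common endpoint form a single smooth flow, since the equation expresses all time derivatives through spatial ones.

Let $\Sigma$ be a closed $m$-manifold, $I$ a compact interval and $c:I\to\R$ a smooth function. On $\R\times\Sigma\times I$, with coordinates $(x,y,t)$, put $r=x-c(t)$ and call $\{r=0\}$ the \emph{wall}. We are given a pair $(\bar g,Z)$ on $\{|r|\le r_0\}$ with
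\begin{align}\label{block}
\bar g=\kappa^{-2}dx^2+\sigma,
\end{align}
where $\sigma$ is a metric on the level sets of $x$. In the rest of this section $\kappa$, $\sigma$, inner products and traces are evaluated on the wall, so they depend only on $(y,t)$. We write $\nu=\kappa\partial_x$ for the unit normal, $e$ for a vector tangent to $\Sigma$, and $H^\top$ for the restriction of a tensor $H$ to $T\Sigma$.

\subsection{The formal expansion}

For small $\ell>0$ introduce the fast variables
\begin{align*}
z=\frac r\ell,&&s=\frac z\kappa,&&\theta=\frac t{\ell^2}.
\end{align*}
A \emph{profile} is a smooth function of $(z,\theta,y,t)\in[-3,\infty)\times(\R/2\pi\mathbb Z)\times\Sigma\times I$, with values in the tensors over $\R\partial_x\oplus T_y\Sigma$, which is a trigonometric polynomial in $\theta$ and decays, with all its derivatives, faster than any power of $z$. It has \emph{parity} $j$ if all its frequencies are congruent to $j$ mod $2$. Its mean in $\theta$ is denoted by $[\,\cdot\,]$. We look for formal series
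\begin{align}\label{ansatz}
g^\ell\sim\bar g+\sum_{j\ge1}\ell^{j/2}H_j,&&X^\ell\sim\sum_{j\ge2}\ell^{j/2-1}Y_j,
\end{align}
where the $H_j$ are symmetric 2-tensor profiles, the $Y_j$ are vector profiles independent of $\theta$, and $Y_1:=0$.

On profiles, $\ell\partial_x$ acts as $\partial_z$ and $\ell^2\partial_t$ acts as $\partial_\theta-\ell c'\partial_z+\ell^2\partial_t$. Expanding the coefficients of $\bar g$ and $Z$ in powers of $r=\ell z$, we obtain
\begin{align}\label{expansion}
\ell^2\big(E(g^\ell,Z+X^\ell)-E(\bar g,Z)\big)\sim\sum_{j\ge1}\ell^{j/2}\big(\mathcal A(H_j,Y_j)+F_j\big).
\end{align}
Here $F_j$ is a profile determined by the $H_i,Y_i$ with $i<j$, and $\mathcal A$ is the linearized defect for a constant metric and for perturbations depending only on $(s,\theta)$:
\begin{align}\label{A}
\notag\mathcal A(H,Y)^\top&=\partial_\theta H^\top-\partial_s^2H^\top,\\
\mathcal A(H,Y)(\nu,e)&=\partial_\theta H(\nu,e)+\partial_s\langle Y,e\rangle,\\
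\notag\mathcal A(H,Y)(\nu,\nu)&=\partial_\theta H(\nu,\nu)-\partial_s^2\tr H^\top+2\partial_s\langle Y,\nu\rangle.
\end{align}
Let $Q$ be the symmetric bilinear form such that $Q(H,H)$ is the quadratic part of $2\Ric$ in the same frozen problem, that is, for the metric $ds^2+\sigma+H(s)$ with $\sigma$ constant. Slow derivatives, the motion of the wall and the variation of the background each cost a positive \emph{integer} power of $\ell$. Since $Y_1=0$, this gives two facts.
\begin{itemize}
\item[(F1)] $F_1=0$ and $F_2=Q(H_1,H_1)$. For $j\ge3$, $H_{j-1}$ enters $F_j$ only through the term $2Q(H_1,H_{j-1})$.
\item[(F2)] If for all $i<j$ the profile $H_i$ has parity $i$, and $Y_i=0$ for odd $i$, then $F_j$ has parity $j$.
\end{itemize}

\begin{lemma}\label{solve}
For every symmetric 2-tensor profile $F$ of parity $j$ there are a profile $H$ of parity $j$ and a $\theta$-independent profile $Y$ with $\mathcal A(H,Y)+F=0$. The profile $Y$ is determined by
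\begin{align}\label{Y}
2\partial_s\langle Y,\nu\rangle=[\tr F^\top-F(\nu,\nu)],&&\partial_s\langle Y,e\rangle=-[F(\nu,e)].
\end{align}
In particular $Y=0$ if $j$ is odd.
\end{lemma}
\begin{proof}
We treat each frequency $\omega$ separately. If $\omega\ne0$, the equation $(i\omega-\partial_s^2)H^\top=-F^\top$ is solved by integrating $-F^\top$ over $\{z\ge-3\}$ against the kernel $(2\lambda)^{-1}e^{-\lambda|s-s'|}$, where $\lambda^2=i\omega$ and $\mathrm{Re}\,\lambda>0$. This preserves rapid decay. The other two equations give $H(\nu,\cdot)$ upon division by $i\omega$. If $\omega=0$, we integrate $\partial_s^2H^\top=F^\top$ twice from infinity and put $H(\nu,\cdot)=0$. The remaining equations are then (\ref{Y}), which we also integrate from infinity.
\end{proof}

\subsection{The drift of a free oscillation}

For $\omega\in\{1,3,5\}$ let $S_\omega(y,t)$ be a complex symmetric 2-tensor on $\Sigma$, and put
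\begin{align}\label{free}
K=\mathrm{Re}\sum_\omega S_\omega e^{i\omega\theta-(1+i)\sqrt{\omega/2}\,s},&&H^\top=K,\quad H(\nu,e)=0,\quad H(\nu,\nu)=\tr K.
\end{align}
Then $\partial_\theta K=\partial_s^2K$, so $\mathcal A(H,0)=0$. We call such an $H$ a \emph{free oscillation}. It has odd parity.

\begin{lemma}\label{drift}
If $H$ is the free oscillation (\ref{free}), the vector profile determined by (\ref{Y}) for $F=Q(H,H)$ is
\begin{align}\label{driftformula}
Y=\sum_\omega\frac{\sqrt{2\omega}}{16}\big(|\tr S_\omega|^2-|S_\omega|^2\big)e^{-\sqrt{2\omega}\,s}\,\nu.
\end{align}
\end{lemma}
\begin{proof}
For a metric $\chi(s)^2ds^2+\varsigma(s)$ on $\R\times\R^m$ the mixed Ricci components vanish, and with $'=\partial_s$,
\begin{align*}
2\Ric^\top&=\chi^{-2}\Big(-\varsigma''+\varsigma'\varsigma^{-1}\varsigma'-\tfrac12\tr(\varsigma^{-1}\varsigma')\varsigma'+\frac{\chi'}\chi\varsigma'\Big),\\
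2\Ric_{ss}&=-\tr(\varsigma^{-1}\varsigma'')+\tfrac12\tr\big((\varsigma^{-1}\varsigma')^2\big)+\frac{\chi'}{\chi}\tr(\varsigma^{-1}\varsigma').
\end{align*}
Taking $\varsigma=\mathrm{Id}+K$ and $\chi^2=1+\tr K$, we find $F(\nu,e)=0$ and
\begin{align*}
F^\top=(\tr K)K''+(K')^2,&&F(\nu,\nu)=\langle K,K''\rangle+\tfrac12|K'|^2+\tfrac12(\tr K')^2.
\end{align*}
Since $K''=\partial_\theta K$, the terms $\tr K\,\tr K''$ and $\langle K,K''\rangle$ have mean zero. Hence
\begin{align*}
\partial_s\langle Y,\nu\rangle=\tfrac14\big[|K'|^2-(\tr K')^2\big]=\sum_\omega\frac\omega8\big(|S_\omega|^2-|\tr S_\omega|^2\big)e^{-\sqrt{2\omega}\,s},
\end{align*}
and we integrate from infinity.
\end{proof}

\subsection{Prescribing the drift}

By the Vandermonde determinant, a unique combination of the three functions $e^{-\sqrt{2\omega}z/\kappa}$ has any given 2-jet at $z=0$. We may therefore define
\begin{align}\label{P}
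P(z,y,t)=1-\sum_\omega p_\omega e^{-\sqrt{2\omega}\,z/\kappa}\qquad\text{by the condition}\qquad P=z^2+O(z^3).
\end{align}
The coefficients $p_\omega$ are smooth functions of $\kappa$ alone. We claim that
\begin{align}\label{Ppos}
P>0\qquad\text{for }z>0.
\end{align}
Indeed, by Rolle's theorem a combination of four real exponentials has at most three zeros, counted with multiplicity, and two of them are at $z=0$. As $P$ is positive for small and for large $z>0$, the number of its zeros in $(0,\infty)$ is even. Hence there are none.

\begin{proposition}[Formal layers]\label{formal}
There are profiles $H_j,Y_j$ for which all terms of (\ref{expansion}) vanish and
\begin{align}\label{jets}
Y_2=c'(1-P)\partial_x,&&Y_j=0\ \text{ for odd }j,&&dx(Y_j)=O(z^3)\ \text{ as }z\to0\ \text{ for }j\ge3.
\end{align}
For every integer $d$, if the series (\ref{ansatz}) are truncated at a sufficiently high order, then
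\begin{align*}
\big\|E(g^\ell,Z+X^\ell)-E(\bar g,Z)\big\|_{C^d(\{-3\ell\le r\le r_0\})}=O(\ell^d).
\end{align*}
\end{proposition}
\begin{proof}
The complex trace-free symmetric 2-tensors on $\Sigma$ form a bundle over $\Sigma\times I$ of real rank $m^2+m-2$. This exceeds $m+1$ because $m\ge2$. By transversality the bundle has a section $\Theta$ with $|\Theta|=1$. For real $\alpha,\beta$ and $S=\alpha\sigma+\beta\Theta$ we have
\begin{align*}
|\tr S|^2-|S|^2=m(m-1)\alpha^2-\beta^2.
\end{align*}
Take $\beta$ to be a large constant and define smooth functions $\alpha_\omega(y,t)>0$ by
\begin{align*}
m(m-1)\alpha_\omega^2-\beta^2=\frac{16\,c'p_\omega}{\kappa\sqrt{2\omega}}.
\end{align*}
Let $H_1$ be the free oscillation with $S_\omega=\alpha_\omega\sigma+\beta\Theta$. By (F1) and Lemma \ref{drift}, $Y_2$ is as in (\ref{jets}).

We now determine $(H_j,Y_j)$, $j\ge2$, inductively by Lemma \ref{solve}. By (F2), $H_j$ has parity $j$ and $Y_j=0$ for odd $j$. For odd $j\ge3$ we are free to add to $H_j$ a free oscillation with $S_\omega=\tilde\alpha_\omega\sigma$, where the $\tilde\alpha_\omega(y,t)$ are real. By (F1) and the polarization of (\ref{driftformula}), this changes $dx(Y_{j+1})$ by
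\begin{align*}
\frac{m(m-1)\kappa}8\sum_\omega\sqrt{2\omega}\,\alpha_\omega\tilde\alpha_\omega e^{-\sqrt{2\omega}\,z/\kappa}.
\end{align*}
Since $\alpha_\omega>0$, there is a smooth choice of the $\tilde\alpha_\omega$ which cancels the 2-jet of $dx(Y_{j+1})$ at $z=0$. This proves (\ref{jets}).

Truncate the series at order $J$. The left side of (\ref{expansion}) is then a smooth function of $\ell^{1/2}$, of $(r,y,t)$, and of finitely many profiles, and it vanishes when these profiles do. Apply Taylor's theorem in $(\ell^{1/2},r)$. The powers of $z=r/\ell$ in the remainder are absorbed by the decay of the profiles, so the result is $O(\ell^{(J+1)/2})$. Each derivative costs at most a factor $\ell^{-2}$, and the last claim follows.
\end{proof}

\section{The Approximation problem}\label{problem}

Fix an auxiliary metric on $M$, with which all norms are taken. For two metrics $g,g'$ define the function
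\begin{align*}
\mathcal D_k(g,g')=|g-g'|+\sum_{i=0}^k\big|\nabla^i\Rm(g)-\nabla^i\Rm(g')\big|,
\end{align*}
where each curvature tensor is differentiated with its own connection. It satisfies the triangle inequality at each point. Note that $\nabla^i\Rm(\Psi^*g)=\Psi^*\nabla^i\Rm(g)$ involves only first derivatives of $\Psi$. Consequently, on a compact set,
\begin{align}\label{natural}
\mathcal D_k(\Psi^*g',g)\to0\qquad\text{as}\qquad\Psi\to\id\text{ in }C^1\ \text{ and }\ g'\to g\text{ in }C^{k+2},
\end{align}
uniformly for $g$ in a given path.

\begin{theorem}\label{thm}
Let $M$ be a connected non-compact manifold without boundary, of dimension $n\ge3$, and let $\bar g$ be any path on $M\times[0,T]$. Let $k\ge0$, $\delta>0$, and let $\varepsilon:M\to(0,\infty)$ be continuous. Then there is a smooth Ricci flow $g$ on $M\times[0,T]$ with $g(0)=\bar g(0)$ and the following properties.
\begin{itemize}
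\item[(i)] There is an open set $\mathcal E\subset(0,T)$ of measure less than $\delta$ such that $\mathcal D_k(g(t),\bar g(t))<\varepsilon$ on $M$ for every $t\in[0,T]\setminus\mathcal E$.
\item[(ii)] There is a set $\mathcal Z\subset\mathcal E$ of Hausdorff dimension zero such that, for every $t\in[0,T]\setminus\mathcal Z$, the same inequality holds outside a compact subset of $M$, which may depend on $t$.
\end{itemize}
Suppose in addition that $A\subset M$ is compact, that no component of $M\setminus A$ is relatively compact, and that $\bar g$ is a Ricci flow near $A\times[0,T]$. Then we may also require that $\|g(t)-\bar g(t)\|_{C^k(A)}<\delta$ for all $t\in[0,T]$.
\end{theorem}

\begin{theorem}\label{closed}
Let $N$ be a closed connected manifold of dimension $n\ge3$, $O\subset N$ a non-empty open set and $\bar g$ any path on $N\times[0,T]$. For all $k\ge0$ and $\delta>0$ there is a path $g$ with $g(0)=\bar g(0)$ such that $\partial_tg+2\Ric(g)$ is supported in $O\times[0,T]$, and such that $\mathcal D_k(g(t),\bar g(t))<\delta$ on $N$ for all $t$ outside an open subset of $(0,T)$ of measure less than $\delta$.
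\end{theorem}

Both theorems are proved in \S\ref{proofs}. We first record two consequences, with $M$ as in Theorem \ref{thm}.

\begin{corollary}\label{cor1}
Let $g_0,g_1$ be any two metrics on $M$ and $T>0$. For all $k$ and $\varepsilon$ as above there is a Ricci flow on $M\times[0,T]$ with $g(0)=g_0$ and $\mathcal D_k(g(T),g_1)<\varepsilon$. If $g_0$ and $g_1$ are complete, it can be chosen complete outside a set of times of Hausdorff dimension zero.
\end{corollary}
\begin{proof}
Apply Theorem \ref{thm} to the linear path from $g_0$ to $g_1$. Decrease $\varepsilon$ so that $|g-\bar g(t)|<\varepsilon$ implies $g\ge\frac12\bar g(t)$, for every $t\in[0,T]$.
\end{proof}

\begin{corollary}\label{cor2}
For every metric $g_0$ on $M$ there is a Ricci flow on $M\times[0,\infty)$ with $g(0)=g_0$ such that $g(t)$ is complete with bounded curvature for all $t$ outside a set of Hausdorff dimension zero, and such that $\{g(t):t\ge0\}$ is dense among all metrics on $M$ for locally uniform convergence.
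\end{corollary}
\begin{proof}
Every manifold carries a complete metric $g_*$ of bounded curvature \cite{Gr}; we use it as the auxiliary metric. Choose metrics $g_1,g_2,\dots$, each equal to $g_*$ outside a compact set, such that every metric is the locally uniform limit of a subsequence. Let $\rho:M\to[1,\infty)$ be smooth and proper, and let $\beta:\R\to[0,1]$ be smooth, with $\beta(0)=1$ and $\beta=0$ on $[1,\infty)$. If $g$ has been constructed up to time $j\ge0$, consider
\begin{align*}
\bar g(t)=\beta\big((t-j)\rho\big)\,g(j)+\Big(1-\beta\big((t-j)\rho\big)\Big)g_{j+1},&&t\in[j,j+1].
\end{align*}
This path ends at $g_{j+1}$, and for each $t>j$ it equals $g_*$ outside a compact set. Apply Theorem \ref{thm} with $k=0$ and $\varepsilon=1/(j+2)$, and concatenate.
\end{proof}

\begin{remark}\label{sharp}
Theorem \ref{thm} is sharp in three respects. It fails for $n=2$, where the flow preserves the conformal class. If (i) holds with $\mathcal E=\emptyset$ for a sequence $\varepsilon\to0$, then we can pass to the limit in $g(t)-g(0)=-2\int_0^t\Ric$, and $\bar g$ is itself a Ricci flow. Finally, $\mathcal Z$ cannot be empty for a path of complete metrics from the Euclidean to the hyperbolic metric on $\R^n$ and small $\varepsilon$, because a complete flow from the Euclidean metric is static \cite{C,HP1}.
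\end{remark}

\begin{remark}
Let $\bar g$ be the constant path at one of the singular solitons of \cite{ACF}. We obtain a flow from that metric which, for almost every $t$, still has the original singularity, with an error in the metric and the curvature that decays as fast as we like. So the opening up of the singularity is selected by the function spaces used in \cite{ACF}, and is not forced by the equation.
\end{remark}

\section{The Iteration}\label{iteration}

In this section and the next, $N$ is a closed manifold of dimension $n\ge3$. Norms $C^k$ of metrics and maps involve spatial derivatives only.

\subsection{The basic step and the DeTurck equation}

\begin{definition}
Let $A\subset B$ be compact subsets of $N$. A \emph{probe} for $(A,B)$ is a smooth embedding $\iota:\{v\in\R^n:|v|\le4\}\to N\setminus A$ whose \emph{core} $\iota(\{|v|\le1\})$ is disjoint from $B$. We put $f=|\iota^{-1}|$ on the image of $\iota$, and $f=4$ elsewhere. A tensor is \emph{primitive} for $(A,B)$ if it equals $a\,df^2$ for some probe and some $a\in C_c^\infty(\{1<f<2\})$.
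\end{definition}

A primitive tensor remains primitive if $A$ and $B$ are slightly enlarged, or if it is pulled back by a diffeomorphism close to the identity. The heart of the paper is the following.

\begin{proposition}\label{step}
Let $g_0,g_1$ be metrics on $N$ such that $g_1-g_0$ is primitive for $(A,B)$. For all $k\ge1$ and $\delta>0$ there are $\tau\in(0,\delta)$, an open set $V\supset B$, a Ricci flow $g$ on $V\times[0,\tau]$, an embedding $\Psi:V\to N$ and a metric $g'$ on $N$ such that $g(0)=g_0$ and $g(\tau)=\Psi^*g'$ on $V$, and
\begin{align*}
\|g'-g_1\|_{C^k(N)}+\|\Psi-\id\|_{C^1(B)}&<\delta,\\
\|\Psi-\id\|_{C^k(A)}+\sup_t\|g(t)-g_0\|_{C^k(A)}&<\delta.
\end{align*}
\end{proposition}

Its proof is deferred to Section \ref{basic}. Both there and here we correct approximate solutions by DeTurck's method. Let $(\hat g,\hat X)$ be a pair on $N$, $R$ a symmetric 2-tensor and $\mu\ge0$ a function. For $g=\hat g+h$ put $W^k=g^{ab}(\Gamma_{ab}^k-\hat\Gamma^k_{ab})$. By \cite[Lemma 2.1]{Shi}, the equation
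\begin{align}\label{DT}
E(\hat g+h,\hat X-W)=E(\hat g,\hat X)-R-\mu h
\end{align}
is the strictly parabolic system
\begin{align}\label{DT2}
\partial_th=g^{ab}\hat\nabla_a\hat\nabla_bh-\mathcal L_{\hat X}h+\widehat{\Rm}*h+\hat\nabla h*\hat\nabla h-\mu h-R.
\end{align}
Here $*$ denotes contractions whose coefficients are smooth in $h$ and bounded by dimensional constants when $|h|\le\frac12$. The system has a smooth solution for a short time, which continues as long as $|h|\le\frac12$ and $|\hat\nabla h|$ is bounded. If $\hat X=0$, $\mu=0$ and $p>\frac n2+2$ is an integer, the usual energy estimate gives
\begin{align}\label{energy}
\frac d{dt}\|h\|^2_{H^p}\le C\big(\|h\|^2_{H^p}+\|R\|^2_{H^p}\big)
\end{align}
while $\|h\|_{H^p}$ is small, the norms being taken in a fixed metric. Since $\partial_t\hat g$ does not appear in (\ref{DT2}), the constants depend only on $p$ and on bounds for $\hat g^{-1}$ and the spatial derivatives of $\hat g$. The case $R=0$ gives the familiar fact that a Ricci flow on $N$ over a compact time interval depends continuously on its initial value in the $C^\infty$ topology.

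\subsection{Broken flows}

A \emph{broken flow} for $(A,B)$ consists of times $0=t_0<t_1<\dots<t_{p+1}=T$ and Ricci flows $G_i$ on $N\times[t_i,t_{i+1}]$, $0\le i\le p$, such that each jump $G_i(t_i)-G_{i-1}(t_i)$ is primitive for $(A,B)$. We write $G(t)=G_i(t)$ on $[t_i,t_{i+1})$ and $G(T)=G_p(T)$.

\begin{lemma}\label{split}
Suppose that no component of $N\setminus A$ is contained in $B$, and let $\bar g$ be a path on $N\times[0,T]$ which is a Ricci flow near $A\times[0,T]$. Then for every sufficiently small compact neighborhood $B'$ of $B$, and all $k$ and $\delta$, there is a broken flow $G$ for $(A,B')$ with $G(0)=\bar g(0)$ and $\sup_t\|G(t)-\bar g(t)\|_{C^k(N)}<\delta$.
\end{lemma}
\begin{proof}
Let $w\in N\setminus A$ and let $\varpi$ be a non-zero covector at $w$. We claim that there is a probe with $1<f(w)<2$ and $df(w)=\varpi$. Let $O$ be the component of $N\setminus A$ containing $w$. The open set $O\setminus B$ is not empty, so it contains the image of a probe which misses $w$. Removing the core of this probe leaves $O$ connected. The compactly supported diffeomorphisms of a connected manifold of dimension at least two act transitively on its non-zero covectors. Composing the probe with a suitable one, supported in $O$ minus the core, proves the claim.

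Near each point of $N\setminus A$ we thus find probes whose tensors $df^2$ form a basis of the symmetric 2-tensors. The support of $E(\bar g)$ is compact and disjoint from $A\times[0,T]$, so a partition of unity gives
\begin{align*}
E(\bar g)=\sum_{i=1}^Le_i\,df_i^2,
\end{align*}
with $e_i$ smooth and compactly supported in $\{1<f_i<2\}\times[0,T]$. Let $B'$ be disjoint from the cores of these $L$ probes.

Let $\Delta$ be $T$ divided by a large integer. Let $\vartheta_i(t)$ be the largest number not exceeding $t$ among $0$ and the times $(j+\frac i{L+1})\Delta$, $j=0,1,\dots$, and put
\begin{align*}
\hat g(t)=\bar g(t)-\sum_{i=1}^L\Big(\int_{\vartheta_i(t)}^te_i\,dt'\Big)df_i^2.
\end{align*}
Then $\hat g-\bar g=O(\Delta)$ in every $C^j(N)$, and $\hat g$ has finitely many jumps, each a multiple of a single $df_i^2$. Between the jumps,
\begin{align*}
E(\hat g)=2\Ric(\hat g)-2\Ric(\bar g)=O(\Delta)
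\end{align*}
in every $C^j(N)$. Solve (\ref{DT}) with $\hat X=0$, $\mu=0$, $R=E(\hat g)$ and $h(0)=0$ on the successive intervals, keeping $h$ continuous across the jumps. By (\ref{energy}), for small $\Delta$ the solution exists up to time $T$ and $\|h\|_{C^{k+2}}=O(\Delta)$. The flow $\Phi_t$ of $-W$ is then $O(\Delta)$-close to the identity in $C^{k+1}$. By (\ref{pull}), $G=\Phi_t^*(\hat g+h)$ is a Ricci flow between the jump times. Its jumps are the pull-backs of those of $\hat g$, so they are primitive for $(A,B')$ when $\Delta$ is small.
\end{proof}

\begin{lemma}\label{remove}
Let $G$ be a broken flow for $(A,B)$, $k\ge1$ and $\delta>0$. There are $\tau_0=0$, $\tau_1,\dots,\tau_p\in(0,\delta)$ and a Ricci flow $g$ near $B\times[0,T]$ such that $\sup_t\|g(t)-G(t)\|_{C^k(A)}<\delta$, and such that on each interval $I_i=[t_i+\tau_i,t_{i+1}]$ we have $g(t)=\Psi_i^*G_i'(t)$ near $B$. Here $\Psi_i$ is an embedding of a neighborhood of $B$, $G_i'$ is a path on $N\times I_i$, $\Psi_0=\id$, $G_0'=G_0$, and
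\begin{align*}
\|\Psi_i-\id\|_{C^1(B)}+\sup_{t\in I_i}\|G_i'(t)-G_i(t)\|_{C^k(N)}<\delta.
\end{align*}
\end{lemma}
\begin{proof}
We use induction on $p$, the case $p=0$ being trivial. Choose compact neighborhoods $A'\subset B'$ of $A,B$ for which all the jumps are still primitive. Take $g=G_0$ on $[0,t_1]$. Starting at time $t_1$, apply Proposition \ref{step} to $G_0(t_1)$ and $G_1(t_1)$. This continues $g$ near $B$ up to time $t_1+\tau_1$, where it equals $\Psi^*g'$.

Let $G^\sharp$ be the broken flow which starts from $g'$ at time $t_1+\tau_1$ and has the same later jumps as $G$. If Proposition \ref{step} is applied with sufficient accuracy, then $\Psi(A)\subset A'$ and $\Psi(B)\subset B'$, and by continuous dependence $G^\sharp$ exists up to time $T$ and is as close to $G$ in $C^k(N)$ as we wish. Apply the inductive hypothesis to $G^\sharp$ and $(A',B')$, pull the resulting flow back by $\Psi$, and concatenate.

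The estimate on $B$ follows because compositions of maps $C^1$-close to the identity are $C^1$-close to it. The estimate on $A$ follows because the jumps vanish near $A$ and we may take $\Psi$ to be $C^{k+1}$-close to the identity on $A$.
\end{proof}

\subsection{Proof of Theorems \ref{thm} and \ref{closed}}\label{proofs}

\begin{proposition}\label{compact}
Let $M$ be a manifold without boundary of dimension $n\ge3$. Let $A\subset B\subset M$ be compact sets such that no component of $M\setminus A$ is contained in $B$, and let $U$ be a neighborhood of $B$. Let $\bar g$ be a path on $M\times[0,T]$ which is a Ricci flow near $A\times[0,T]$. For all $k\ge1$ and $\delta>0$ there are a path $g$ on $M\times[0,T]$ and finitely many open intervals $J_i\subset(0,T)$ such that:
\begin{itemize}
\item[(a)] $g=\bar g$ at $t=0$ and outside $U$, and $g$ is a Ricci flow near $B\times[0,T]$;
\item[(b)] $\|g(t)-\bar g(t)\|_{C^k(A)}<\delta$ for all $t$;
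\item[(c)] $\sum|J_i|^{1/k}<\delta$, and $\mathcal D_k(g(t),\bar g(t))<\delta$ on $M$ for $t\notin\bigcup J_i$.
\end{itemize}
\end{proposition}
\begin{proof}
Shrinking $U$, we may assume that it lies in the interior of a smooth compact domain $\Omega\subset M$. Let $N$ be the double of $\Omega$ (or $\Omega$ itself if it has no boundary), and extend $\bar g|_\Omega$ to a path on $N$. A component of $N\setminus A$ contained in $B$ would be a component of $M\setminus A$, so there is none. Choose $B'\subset U$ as in Lemma \ref{split}, and a cut-off function $\zeta$ supported in the interior of $B'$ and equal to $1$ near $B$.

Lemma \ref{split} gives a broken flow $G$ for $(A,B')$ which is close to $\bar g$ in $C^{k+2}$. This fixes the number of jumps. Lemma \ref{remove}, with order $k+2$, then gives a Ricci flow $g^\flat$ near $B'\times[0,T]$. We take its accuracy so high that the intervals $J_i=(t_i-\tau_i,t_i+2\tau_i)$, $1\le i\le p$, are disjoint, lie in $(0,T)$ and satisfy the first inequality in (c).

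Using the exponential map of the auxiliary metric, put $\tilde\Psi_i(w)=\exp_w\big(\zeta(w)\exp_w^{-1}\Psi_i(w)\big)$. This is a diffeomorphism of $M$ which is $C^1$-close to the identity, equals $\Psi_i$ near $B$, and equals the identity outside $B'$. For $t\in I_i$ let
\begin{align*}
\tilde g=\tilde\Psi_i^*\big(\zeta G_i'+(1-\zeta)\bar g\big).
\end{align*}
Then $\tilde g=g^\flat$ near $B$, $\tilde g=\bar g$ outside $B'$ and at $t=0$, and $\mathcal D_k(\tilde g,\bar g)$ is small by (\ref{natural}). Finally let $\beta(t)\in[0,1]$ be smooth, equal to $1$ outside $\bigcup J_i$ and to $0$ near each $[t_i,t_i+\tau_i]$, $i\ge1$. The path
\begin{align*}
g=\beta\tilde g+(1-\beta)\big(\zeta g^\flat+(1-\zeta)\bar g\big)
\end{align*}
has the required properties.
\end{proof}

Theorem \ref{closed} is the case $M=U=N$, $A=\emptyset$, $B=N\setminus O$.

\begin{proof}[Proof of Theorem \ref{thm}]
We may assume $\delta<1$. Put $A_0=A$, or $A_0=\emptyset$ if no set $A$ is given. Choose an exhaustion of $M$ by compact sets $A_j\subset\mathrm{int}\,A_{j+1}$ such that no component of $M\setminus A_j$ is relatively compact. Such sets are obtained by adding to smooth compact domains the relatively compact components of their complements.

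Let $g^0=\bar g$. Given $g^j$, which is a Ricci flow near $A_j\times[0,T]$, let $g^{j+1}$ be given by Proposition \ref{compact} for the sets $A_j\subset A_{j+1}$ and $U=\mathrm{int}\,A_{j+2}$, with order $k+j+1$ and accuracy $\delta_j$. Let $\mathcal E_j$ be the union of the corresponding intervals. We choose
\begin{align*}
\delta_j\le2^{-j-2}\min\Big\{\delta,\ \min_{A_{j+2}}\varepsilon\Big\},
\end{align*}
and so small that $g^{j+1}\ge(1-2^{-j-2})g^j$ on $A_j\times[0,T]$.

By (b), the $g^j$ converge with all spatial derivatives, uniformly on compact subsets of $M\times[0,T]$, to a positive definite limit $g$ with $g(0)=\bar g(0)$. On each compact set the $g^j$ eventually solve the Ricci flow, so their time derivatives converge as well and $g$ is a smooth Ricci flow. The estimate on $A$ also follows from (b).

Since $g^{i+1}=g^i$ outside $A_{i+2}$, property (c) gives
\begin{align*}
\mathcal D_k\big(g(t),g^j(t)\big)\le\sum_{i\ge j}2^{-i-2}\varepsilon<\varepsilon\quad\text{on }M,\qquad\text{for }t\notin\bigcup_{i\ge j}\mathcal E_i.
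\end{align*}
For $j=0$ this is (i), with $\mathcal E=\bigcup_i\mathcal E_i$. Since $g^j=\bar g$ outside $A_{j+1}$, it also gives (ii), with $\mathcal Z=\bigcap_j\bigcup_{i\ge j}\mathcal E_i$. Finally, let $\alpha>0$ and $j>1/\alpha$. The intervals of the $\mathcal E_i$ with $i\ge j$ cover $\mathcal Z$, and the sum of the $\alpha$-th powers of their lengths is at most $\sum_{i\ge j}\delta_i$, which tends to zero. Hence $\mathcal Z$ has Hausdorff dimension zero.
\end{proof}

\section{The Basic step in the iteration: Proof of Proposition \ref{step}}\label{basic}

Write $g_1-g_0=a\,df^2$. Choose $r_0\in(0,\frac14)$ such that $B\subset V:=\{f>1+2r_0\}$. There are two small parameters, first $\tau$ and then $\ell$. Constants $C_0$ are independent of both. Constants $C$ may depend on $\tau$ but not on $\ell$, and $o(1)$ refers to the limit $\ell\to0$ with $\tau$ fixed.

\subsection{The background and the wall}

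The wall will be the sphere $\{f=c(t)\}$, where
\begin{align*}
c(t)=1+\frac{8t(\tau-t)}{\tau^2},&&t\in[0,\tau].
\end{align*}
It moves from $f=1$ to $f=3$ and back. Let $\mathcal F=\{f\ge c(t)\}\subset N\times[0,\tau]$ be the region in front of it.

Let $G$ be the Ricci flow on $N\times[0,\tau]$ starting from $g_0$, and let $G'$ be the Ricci flow on $N\times[\frac\tau2,\tau]$ starting from $G(\frac\tau2)+a\,df^2$. For small $\tau$ both exist, with derivatives bounded independently of $\tau$. Outside the support of $a$, the difference $G'-G$ vanishes to infinite order at $t=\frac\tau2$. Choose cut-off functions $\chi$ on $N$ and $\beta(t)$ such that $\chi=1$ on $\{f\le2\}$, $\chi$ is supported in $\{f<\frac52\}$, $\beta=1$ near $\frac\tau2$, and $\beta=0$ for $t\ge\frac{5\tau}8$. Put
\begin{align*}
\bar g=G\ \text{ for }t\le\tfrac\tau2,&&\bar g=\beta\chi G+(1-\beta\chi)G'\ \text{ for }t\ge\tfrac\tau2.
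\end{align*}
This is a smooth path. Since $c>\frac52$ on $[\frac\tau2,\frac{5\tau}8]$, it is a Ricci flow near $\mathcal F$, and its derivatives on $\mathcal F$ are bounded independently of $\tau$. Moreover, for each $j$,
\begin{align}\label{ends}
\|\bar g(\tau)-g_1\|_{C^j(N)}+\sup_t\|\bar g(t)-g_0\|_{C^j(A)}\le C_0\tau.
\end{align}

On the shell $\{\frac12\le f\le4\}$ we use the coordinates $x=f$ and $y=\pi_t$, where $\pi_t$ is the projection onto $\Sigma=\iota(\{|v|=4\})$ along the gradient lines of $f$ for $\bar g(t)$. Then $\bar g$ has the form (\ref{block}). The time derivative at a fixed point of $N$ becomes $\partial_t+\mathcal L_Z$, where $Z=\partial_t\pi_t$ satisfies $dx(Z)=0$. On $\mathcal F$, the map $\pi_t$ and the field $Z$ depend only on the values of $\bar g$ in $\mathcal F$. Hence
\begin{align}\label{Z}
|Z|+|\partial_xZ|+|\partial_yZ|\le C_0\qquad\text{for }c(t)\le x\le4.
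\end{align}
The gradient lines of $f$ are the same for $g_0$ and for $g_0+a\,df^2$; this is why we need the change of metric to be primitive. Therefore (\ref{ends}) implies
\begin{align}\label{pi}
\|\pi_\tau-\pi_0\|_{C^2}\le C_0\tau.
\end{align}

\subsection{From the formal layer to an exact solution}

Put $d=k+13$, and let $(g^\ell,X^\ell)$ be a truncation of the series of Proposition \ref{formal} for $(\bar g,Z)$. Fix a smooth function $\zeta:\R\to[0,1]$ which vanishes on $(-\infty,0]$ and equals $1$ on $[1,\infty)$. With $r=f-c(t)$ and $z=r/\ell$, define a pair on $N\times[0,\tau]$ by
\begin{align*}
\hat g=\bar g+\varphi\,(g^\ell-\bar g),&&\hat X=\varphi X^\ell,&&\varphi=\zeta(z+3)\,\zeta(2-2r/r_0).
\end{align*}
It equals $(\bar g,0)$ outside $\{-3\ell\le r\le r_0\}$. Set
\begin{align*}
R=\zeta(z+2)\big(E(\hat g,\hat X)-E(\bar g)\big),&&\mu=\mu_0\ell^{-2}\zeta(z+7)\,\zeta(-1-z),
\end{align*}
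where $\mu_0$ is a constant chosen below. For $r\ge r_0/2$ the profiles are smaller than any power of $\ell$, with all derivatives. So if the order of truncation is high enough, $R$ and its space and time derivatives up to order $d$ are $O(\ell^d)$.

\begin{lemma}\label{exact}
For a suitable $\mu_0$ and all small $\ell$, the solution of (\ref{DT}) with $h(0)=0$ exists on $[0,\tau]$, and
\begin{align*}
\sup_t\big(\|h(t)\|_{C^{k+2}(N)}+\|W(t)\|_{C^{k+1}(N)}\big)\le C\ell^{10}.
\end{align*}
\end{lemma}
\begin{proof}
In this proof pointwise norms are taken in $\hat g$. We work on the maximal interval on which $|h|\le\varepsilon_0$ and $|\hat\nabla h|\le1$, where $\varepsilon_0$ is a small dimensional constant.

Let $\vartheta$ be a smooth non-decreasing function which is the identity on $[-r_0,r_0]$ and locally constant outside $[-2r_0,2r_0]$. Then
\begin{align*}
\varrho=\vartheta(r)+4\ell,&&q=(\varrho^2+\ell^2)^{1/2}
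\end{align*}
are smooth on $N\times[0,\tau]$. Put $\mathcal H=\partial_t+\hat X-g^{ab}\hat\nabla_a\hat\nabla_b$. The field $\hat X$ is bounded, the layer has amplitude $\ell^{1/2}$, and the profiles decay faster than $(1+|z|)^{-2}$. Therefore
\begin{align}\label{pot}
|\widehat{\Rm}|+|\partial_t\hat g|+|\hat\nabla\hat X|\le C+C\ell^{1/2}q^{-2},&&|\mathcal H\varrho|\le C+C\ell^{1/2}q^{-1}.
\end{align}
In the evolution of $|h|^2$ under (\ref{DT2}), the term $-2g^{ab}\langle\hat\nabla_ah,\hat\nabla_bh\rangle$ absorbs $h*\hat\nabla h*\hat\nabla h$, since $\varepsilon_0$ is small. Hence
\begin{align}\label{hsq}
\mathcal H|h|^2\le\big(C+C\ell^{1/2}q^{-2}-2\mu\big)|h|^2+|R|^2.
\end{align}

We compare $|h|^2$ with $w=\ell^{2d-2}e^{\lambda t}q^{1/2}$, where $\lambda>0$. For small $\ell$ we have $|R|^2\le w$, and
\begin{align*}
\frac{\mathcal Hw}w=\lambda+\frac{\varrho}{2q^2}\mathcal H\varrho+\frac{\varrho^2-2\ell^2}{4q^4}|d\varrho|_g^2.
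\end{align*}
Consider the last term. Where $|\varrho|\le2\ell$ it is at least $-C\ell^{-2}$, and there $\mu=\mu_0\ell^{-2}$. Where $|\varrho|\ge2\ell$ it is at least $|d\varrho|_g^2/(10q^2)$. Also $|d\varrho|_g$ is bounded below on $\{|r|\le r_0\}$, and $q\ge r_0/2$ outside this set. So if $\mu_0$ is large, the sum of the last term and $2\mu$ is everywhere at least $c_1q^{-2}-C$, with $c_1>0$ independent of $\ell$.

At a first point where $|h|^2=w$ we would have $\mathcal H|h|^2\ge\mathcal Hw$. By (\ref{pot}) and (\ref{hsq}), this gives
\begin{align*}
\lambda+c_1q^{-2}\le C+Cq^{-1}+C\ell^{1/2}q^{-2},
\end{align*}
with $C$ independent of $\lambda$ and $\ell$. This is impossible for all small $\ell$, once $\lambda$ is fixed large enough. Thus $|h|^2<w$, and so $|h|\le C\ell^{d-1}$.

Now rescale local coordinates by $\ell$ and time by $\ell^2$. All derivatives of $\hat g$, $\ell\hat X$ and $\ell^2\mu$ become uniformly bounded. We may regard (\ref{DT2}) as a linear system for $h$ with bounded coefficients, whose principal part is scalar, uniformly elliptic and Lipschitz in space. The interior $W^{2,1}_p$ estimates for such equations \cite{K}, followed by the Schauder estimates \cite[Chapter IV]{LSU}, give
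\begin{align*}
\ell^j|\hat\nabla^jh|\le C\ell^{d-1},&&j\le k+2.
\end{align*}
These estimates hold up to $t=0$ because $h(0)=0$. For small $\ell$ they improve the two bounds that we assumed, so the solution exists on $[0,\tau]$. As $W=g^{-1}*\hat\nabla h$ and $d=k+13$, the lemma follows.
\end{proof}

Let $g=\hat g+h$ and $X=\hat X-W$. By (\ref{DT}), $E(g,X)=E(\bar g)$ on $\{z\ge-1\}$. Hence
\begin{align}\label{zero}
E(g,X)=0\qquad\text{near }\mathcal F.
\end{align}

\subsection{The trajectories}

Let $\Phi_t$ be the flow of $X$ on $N$.

\begin{lemma}\label{traj}
For small $\ell$, the trajectories which start in $V$ stay in the interior of $\mathcal F$ and end in $\{f>1+r_0\}$. Moreover,
\begin{align*}
\|\Phi_\tau-\id\|_{C^1(V)}\le C_0\tau+o(1),&&\sup_t\|\Phi_t-\id\|_{C^{k+1}(A)}=o(1).
\end{align*}
\end{lemma}
\begin{proof}
On $\{f\ge\frac72\}$ we have $X=-W$. So on $\{f\ge\frac{15}4\}$, which contains $A$, the maps $\Phi_t$ tend to the identity in $C^{k+1}$. It remains to consider the trajectories starting in $\{1+2r_0<f\le\frac{15}4\}$. By (\ref{jets}) and Lemma \ref{exact}, in the region $c(t)<x\le4$ they satisfy
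\begin{align}\label{ode}
\dot x=c'(1-P)+\ell u+e_1,&&\dot y=Z+\ell v+e_2.
\end{align}
Here $u,v$ are polynomials in $\ell$ whose coefficients are $\theta$-independent profiles, $u=O(z^3)$ as $z\to0$, and $e_1,e_2$ are $O(\ell^{10})$ in $C^1$.

\emph{A coordinate which undoes the compression.} Using (\ref{Ppos}), define for $z>0$
\begin{align*}
\Lambda(z,y,t)=z-\int_z^\infty\Big(\frac1P-1\Big)dz',&&\xi=c(t)+\ell\Lambda.
\end{align*}
Then $\partial_x\xi=1/P>0$, so $(\xi,y)$ are coordinates in front of the wall. The difference $\Lambda-z$ decays rapidly as $z\to\infty$. Thus $\xi-x\to0$ with all derivatives wherever $r$ is bounded away from zero.

For $z\le1$, (\ref{P}) shows that $1/P-z^{-2}$ is $z^{-1}$ times a smooth function of $(z,y,t)$. Since the leading term $z^{-2}$ does not depend on $(y,t)$, we have for $z\le1$
\begin{align}\label{Lambda}
|\partial^j(\Lambda+z^{-1})|\le C(1+|\log z|),&&|\partial_z\partial^j(\Lambda+z^{-1})|\le Cz^{-1},
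\end{align}
where $\partial^j$ is any derivative of order $0\le j\le2$ in $(y,t)$. We work in the region $\{\xi\ge0,\ x\le4\}$. There $\ell\Lambda\ge-3$, so for small $\ell$
\begin{align}\label{zlow}
z\ge\ell/4.
\end{align}

\emph{The equations in the new coordinates.} By (\ref{ode}), $\ell\dot z=-c'P+\ell u+e_1$. The terms containing $c'$ therefore cancel in $\dot\xi$, and
\begin{align*}
\dot\xi=\ell U+e_3,&&U=\frac uP+\partial_t\Lambda+\partial_y\Lambda\cdot(Z+\ell v),&&e_3=\frac{e_1}P+\ell\,\partial_y\Lambda\cdot e_2.
\end{align*}
The quotient $u/P$ is smooth up to $z=0$. So by (\ref{Lambda}), as a function of $(z,y,t)$,
\begin{align*}
|U|+|\partial_yU|\le C(1+|\log z|),&&|\partial_zU|\le Cz^{-1}&&\text{for }z\le1,
\end{align*}
while $U$, $\partial_yU$ and $\partial_zU$ are $O(z^{-2})$ for $z\ge1$. Derivatives in the coordinates $(\xi,y)$ are given by
\begin{align*}
\partial_\xi=\ell^{-1}P\,\partial_z=P\,\partial_x,&&\partial_y|_\xi=\partial_y|_z-P\,\partial_y\Lambda\,\partial_z.
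\end{align*}
Here $P\le Cz^2$ for $z\le1$. Also $P\le C_0$ for all $z\ge0$, because $P$ depends on $(y,t)$ only through $\kappa$, which is bounded above and below independently of $\tau$. Together with (\ref{Z}) and (\ref{zlow}), this gives the following bounds.
\begin{itemize}
\item $\ell U$, $\ell v$ and their derivatives $\partial_y|_\xi$ are $O(\ell|\log\ell|)$.
\item $\partial_\xi(\ell U)=P\partial_zU$ and $\partial_\xi(\ell v)=P\partial_zv$ are bounded by $C\min(z,z^{-1})$.
\item $Z$ and its first derivatives in $(\xi,y)$ are bounded by $C_0+o(1)$.
\item $e_2$, $e_3$ and their first derivatives in $(\xi,y)$ are $O(\ell^7)$.
\end{itemize}
The vector field $\mathcal V=(\dot\xi,\dot y)$ thus satisfies
\begin{align}\label{V}
|\dot\xi|=o(1),&&|\mathcal V|\le C_0+o(1),&&|D\mathcal V|\le C_0+C\min(z,z^{-1})+o(1).
\end{align}

\emph{Integration.} By (\ref{V}), $\xi(t)=\xi(0)+o(1)=x(0)+o(1)$, uniformly over our trajectories. So they never leave the region $\{\xi>0,\ x<4\}$, and by (\ref{zlow}) they stay strictly in front of the wall. At time $\tau$ we have $\xi\ge1+2r_0-o(1)$. Since $c(\tau)=1$ and $\xi$ is increasing in $x$, they end in $\{x>1+r_0\}$.

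Fix $L>1$. Whenever $L^{-1}\le z(t)\le L$ we have $\xi(t)-c(t)=O(\ell)$, and hence $|c(t)-x(0)|=o(1)$. As $c$ is a non-constant quadratic polynomial, the set of such times has measure $o(1)$, uniformly in the starting point. At all other times $\min(z,z^{-1})\le L^{-1}$. Since $L$ is arbitrary,
\begin{align*}
\int_0^\tau\min(z,z^{-1})\,dt=o(1)
\end{align*}
uniformly. By (\ref{V}) and Gronwall's inequality, the map $(\xi,y)(0)\mapsto(\xi,y)(\tau)$ is within $C_0\tau+o(1)$ of the identity in $C^1$. On $\{x\ge1+r_0\}$, the coordinates $(\xi,y)$ converge smoothly to $(f,\pi_0)$ at time $0$ and to $(f,\pi_\tau)$ at time $\tau$. The estimate for $\Phi_\tau$ now follows from (\ref{pi}).
\end{proof}

\subsection{Conclusion}

By (\ref{pull}), (\ref{zero}) and Lemma \ref{traj}, $\Phi_t^*g$ is a Ricci flow on $V\times[0,\tau]$. At the times $0$ and $\tau$ we have $\hat g=\bar g$ on $\{f\ge1+r_0\}$. So this flow starts from $g_0$ and ends at $\Psi^*g'$, where
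\begin{align*}
\Psi=\Phi_\tau|_V,&&g'=\bar g(\tau)+h(\tau).
\end{align*}
Near $A$ we have $\hat g=\bar g$ at all times. By (\ref{ends}) and Lemmas \ref{exact} and \ref{traj}, each of the four quantities estimated in Proposition \ref{step} is at most $C_0\tau+o(1)$. Choosing first $\tau$ and then $\ell$ small proves Proposition \ref{step}, and with it Theorems \ref{thm} and \ref{closed}.$\qquad\blacksquare$

\end{document}
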